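\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.80]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfi}[thm]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Pea}{P_{e,a}(G)}
\newcommand{\Pee}{P_{e,e}(G)}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tn}{\tilde{\nabla}}
\numberwithin{equation}{section}

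\begin{document}
\title{Lowlying spectrum of Witten Laplacians on whole pinned\\ path groups and the spectral gap of loop groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a compact connected Lie group, and let $-L_\la$ be the Witten Laplacian on functions associated with the Brownian bridge from $e$ to $a$ with variance parameter $\la^{-1}$. Aida determined the limit, as $\la\to\infty$, of the lowlying discrete Dirichlet spectrum of $-\la^{-1}L_\la$ on certain domains containing finitely many geodesics, for $a$ outside the cut-locus. We determine the limit of the spectrum, with multiplicities, for every $a$ and for a class of domains which contains his. When $G$ is semisimple, the class contains the whole path space. For simply connected $G$ we also prove that $-L_\la$ has a spectral gap for every $\la>0$ and every $a$, we find the asymptotics of the gap, and we show that the logarithmic Sobolev inequality fails. On the based loop group the limit spectrum is $\{0,1\}\cup[2,\infty)$. The main new tool is a Hardy type inequality which bounds the end point of the stochastic development by the Dirichlet form.
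\end{abstract}

\tableofcontents

\section{Introduction}

Let $E$ be a Morse function on a closed manifold, and consider the generator of the Dirichlet form of the measure $e^{-\la E}dx$. After division by $\la$, its lowlying spectrum approaches that of a direct sum of harmonic oscillators, one for each critical point (see \cite{simon} for the method). On a noncompact space one also needs an estimate which prevents functions of bounded energy from escaping to infinity.

We study this problem on the space $\Pea$ of continuous paths from $e$ to $a$ in a compact connected Lie group $G$. The Brownian bridge measure $\nu_{\la,a}$ plays the role of $e^{-\la E}dx$, with $E$ the energy of a path. The critical points are the geodesics $l_\xi(t)=e^{t\xi}$, $e^\xi=a$, and there are infinitely many of them. To each one corresponds an Ornstein--Uhlenbeck type operator $M_\xi$ on a Wiener space.

The closest earlier work is that of Aida \cite{a25}, which builds on \cite{a03,a08}. He assumes that $a$ is not in the cut-locus of $e$, and imposes the Dirichlet condition on one of four kinds of domains, containing the minimal geodesic and finitely many others. He proves that, away from the essential spectra of the $M_\xi$, the spectrum consists of eigenvalues converging to those of the $M_\xi$. The domain is needed because no suitable lower bound for the operator at infinity was available.

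The same difficulty appears at fixed $\la$. Gross proved a logarithmic Sobolev inequality on the loop group with an unbounded potential term \cite{g91}, and the irreducibility of the Dirichlet form on each homotopy class \cite{g93}. Driver and Lohrenz \cite{dl} obtained an inequality without potential for a different measure, the heat kernel measure. For the bridge measure, Eberle \cite{eberle} found simply connected compact manifolds whose loop spaces have no spectral gap, and Chen, Li and Wu \cite{clw} proved a gap over hyperbolic spaces. Aida \cite{a15} computed the asymptotics of the gap over a class of manifolds with a pole, and noted that no simply connected compact manifold was known to have a loop space with a gap. We are not aware of a later example. The validity of the logarithmic Sobolev inequality on $\Pea$ is stated as an open question in \cite[Section 2.5]{a25}.

Our main theorem (Theorem~\ref{main}) removes the need for a domain when $G$ is semisimple, and removes the condition on $a$ for all $G$. It contains the theorem of \cite{a25}, which is not used in the proof. Degenerate geodesics are allowed, and each of them contributes a half line to the limit spectrum. For simply connected $G$, Theorem~\ref{gap} gives the Poincar\'e inequality for all $\la$ and $a$, and answers the question on the logarithmic Sobolev inequality in the negative.

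The missing estimate is the following. Let $B=\int_0^1\circ d\gamma_t\,\gamma_t^{-1}$ and let $G$ be semisimple. Then
\[
\int |B|\,f^2\,d\nu_{\la,a}\le C\int\bigl(\la^{-1}|\nabla f|^2+f^2\bigr)\,d\nu_{\la,a}.
\]
It expresses the instability of long geodesics. We prove it by completing a square along finitely many circles in $\g$. Gross's potential is of order $|B|^2$ and cannot be absorbed by this bound. However, the bound confines functions of bounded energy to a region where the potential is bounded, up to a small error, and this is enough.

For the local analysis we use the coordinates of Gross's proof in \cite{g91} in place of the rough path charts of \cite{a25}. We compare operators through approximate intertwining maps, in the manner of Post \cite{post}.

Section 2 contains the setting and the results. The Hardy type inequalities are proved in Section 3. Section 4 gives two changes of variables and localizes functions of bounded energy near the geodesics. In Section 5 we compare the operator with $M_\xi$. The main theorem is proved in Section 6, and the results on the spectral gap in Section 7.

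\section{Preliminaries and statement of results}

\subsection{Witten Laplacians on pinned path groups}

We realize $G$ as a group of unitary matrices. We fix an $\Ad$-invariant inner product on $\g$ and an orthonormal basis $u_1,\dots,u_d$. The Lie algebra is the orthogonal sum of its center and $\s=[\g,\g]$, and $x^\s$ denotes the component of $x$ in $\s$. For $x\in\g$ we put $l_x(t)=e^{tx}$. For a matrix valued path on $[0,1]$, the symbols $|\cdot|_2$, $|\cdot|_\infty$ and $[\,\cdot\,]_\alpha$ denote the $L^2$ norm, the supremum norm and the H\"older seminorm. We always take $0<\alpha<1/2$. The symbol $\|\cdot\|$ is the $L^2$ norm for the probability measure in use, or an operator norm.

We fix an arbitrary $\la_0>0$, let $\la\ge\la_0$, and put $\ep=\la^{-1/2}$. Constants $C$ never depend on $\la$ unless we say so.

Let $p(t,x,y)$ be the kernel of $e^{t\Delta/2}$, and put $p_a=p(\la^{-1},e,a)$. Let $\nu_\la$ be the law of the Brownian motion from $e$ with kernel $p(\la^{-1}t,x,y)$ on the path space $P_e(G)$. Let $\nu_{\la,a}$ be the bridge measure on $\Pea$, so that $\nu_\la=\int_G p_a\nu_{\la,a}\,da$. Integrals without a specified measure are taken with respect to $\nu_{\la,a}$.

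Let $H$ be the space of paths $h:[0,1]\to\g$ with $h_0=0$ and $|h|=|\dot h|_2<\infty$, and let $H_0=\{h\in H: h_1=0\}$. We identify $H$ with the orthogonal sum $H_0\oplus\g$ through $(h,v)\mapsto h_t+tv$. For a smooth cylindrical function $f$ we put
\[
\nabla_hf(\gamma)=\frac{d}{ds}f(e^{sh}\gamma)\Big|_{s=0}.
\]
This defines a gradient $\nabla f$, with values in $H_0$ on $\Pea$ and in $H$ on $P_e(G)$. The Dirichlet form $\E_\la$ is the closure of $\int|\nabla f|^2$, and $-L_\la$ is its nonnegative generator. We write
\[
\fa(f,g)=\ep^2\E_\la(f,g),\qquad \|f\|_*^2=\fa(f,f)+\|f\|^2 .
\]

On each of the spaces that occur, $\A$ denotes the intersection over $p<\infty$ of the closures of the smooth cylindrical functions in the norms $\|f\|_{L^p}+\|\nabla f\|_{L^p}$. It is an algebra and a form core, and it is stable under Lipschitz maps. We prove inequalities for $f\in\A$. Those whose right side is a multiple of $\|f\|_*^2$ extend to $\rD(\E_\la)$ by Fatou's lemma, and we use this without comment.

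The two stochastic developments of $\gamma$ are
\[
b_t=\int_0^t\circ d\gamma_s\,\gamma_s^{-1},\qquad w_t=\int_0^t\gamma_s^{-1}\circ d\gamma_s .
\]
We put $B=b_1$, $\beta_t=b_t-tB$ and $(b,h)=\int_0^1\langle\dot h,db\rangle$. The following facts are standard; see \cite{mm,g91,driver,a95} and \cite[Section 2]{a25}.

\begin{enumerate}
\item[(F1)] Under $\nu_{\la,a}$, each of $b$ and $w$ is the sum of a Brownian motion of variance $\ep^2t$ and an adapted process whose total variation is in every $L^p$.
\item[(F2)] If $k$ is a path of finite energy in $G$ with $k_0=e$, then
\begin{align}
p_{k_1a}\int f\,d\nu_{\la,k_1a}&=p_a\int f(k\gamma)\exp\Bigl(-\la\int_0^1\langle k^{-1}\dot k,db\rangle-\frac\la2|k^{-1}\dot k|_2^2\Bigr)d\nu_{\la,a},\label{left}\\
p_{ak_1}\int f\,d\nu_{\la,ak_1}&=p_a\int f(\gamma k)\exp\Bigl(-\la\int_0^1\langle \dot kk^{-1},dw\rangle-\frac\la2|\dot kk^{-1}|_2^2\Bigr)d\nu_{\la,a}.\label{right}
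\end{align}
In particular $B$ and $w_1$ have exponential moments of all orders. Moreover
\begin{equation}\label{ibp}
\int\nabla_hf=\la\int(b,h)f\qquad(f\in\A,\ h\in H_0).
\end{equation}
\item[(F3)] The entries of $b_t$ and $w_t$ belong to $\A$, and
\[
\nabla_hb_t=h_t+\int_0^t[h_s,db_s],\qquad \nabla_hw_t=\int_0^t\Ad(\gamma_s^{-1})\dot h_s\,ds .
\]
\item[(F4)] The map $\gamma\mapsto\omega=w/\ep$ identifies $(P_e(G),\nu_\la)$ with the standard Wiener space $W$ over $\g$, and it preserves $\A$. If $D$ is the Malliavin derivative, then $\ep\nabla F=O_\gamma DF$, where $O_\gamma h=\int_0^\cdot\Ad(\gamma_s)\dot h_s\,ds$ is an orthogonal operator on $H$.
\end{enumerate}

For $h\in H_0$ we have $\nabla_hB=-\int_0^1[\dot h,b]\,dt$. The path norms above of $\gamma$, $b$ and $w$ that we use are limits of Lipschitz functions of finitely many values, and they belong to $\A$. On $\Pea$, (F3) gives
\begin{equation}\label{grad}
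|\nabla B|\le C\bigl(|B^\s|+|\beta|_2\bigr),\quad |\nabla B|\le C|b|_2,\quad
\bigl|\nabla|b|_2\bigr|\le C(1+|b|_2),\quad \bigl|\nabla[\gamma]_\alpha\bigr|\le C(1+[\gamma]_\alpha).
\end{equation}

\subsection{The Hessian of the energy and Ornstein--Uhlenbeck type operators}

Let $V_a=\{\xi\in\g:e^\xi=a\}$. For $\xi\in\g$ and a continuous path $h$ in $\g$, put
\[
(T_\xi h)_t=\int_0^t[h_s,\xi]\,ds-t\int_0^1[h_s,\xi]\,ds .
\]
The Hessian of the energy at $l_\xi$ is the operator $I+T_\xi$ on $H_0$ \cite{a03}.

Let $\pm2\pi i\theta_j(\xi)$, with $\theta_j(\xi)>0$, be the nonzero eigenvalues of $\ad\,\xi$. Identify the corresponding real planes in $\g$ with $\mathbb C$. The paths $c(e^{2\pi imt}-1)$ in these planes are eigenvectors of $T_\xi$. Hence the eigenvalues $\zeta_k(\xi)$ of $I+T_\xi$ are the numbers $1\pm\theta_j(\xi)/m$ ($m\ge1$), each counted twice, together with $1$ counted infinitely often.

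We call $\xi$ \emph{degenerate} if some $\zeta_k(\xi)$ vanishes. This happens exactly when $\exp$ is not a local diffeomorphism at $\xi$. We put
\begin{equation}\label{E0}
E_0(\xi)=\sum_{\zeta_k(\xi)<0}|\zeta_k(\xi)|=2\sum_j\sum_{m\ge1}\Bigl(\frac{\theta_j(\xi)}m-1\Bigr)^+ .
\end{equation}

The path $\eta_t=\omega_t-t\omega_1$ is a standard Brownian bridge, independent of $\omega_1$. Let $M_\xi$ be the self-adjoint operator in $L^2$ of the law of $\eta$ which is associated with the closure of
\[
F\longmapsto\bigl\|DF+\tfrac12(T_\xi\eta)F\bigr\|^2 .
\]
For nondegenerate $\xi$, it is unitarily equivalent to the Ornstein--Uhlenbeck type operator of \cite[Section 2.4]{a25} divided by $\la$.

In an eigenbasis of $T_\xi$, the form is the sum of the forms $\|(\partial_k+\frac12(\zeta_k-1)x_k)F\|^2$ in independent standard normal variables $x_k$. The $k$th of these corresponds to $-\partial^2+\zeta_k^2x^2/4-\zeta_k/2$ on $L^2(\RR,dx)$. Since $\sum(\zeta_k-1)^2<\infty$, the product of the normalized ground states over all $k$ with $\zeta_k\neq0$ converges in the form norm of those variables. Separation of variables therefore gives the spectrum $\Lambda(\xi)$ of $M_\xi$:
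\begin{itemize}
\item If $\xi$ is nondegenerate, then $M_\xi$ has an orthonormal basis of eigenvectors. The eigenvalues are $E_0(\xi)+\sum_kn_k|\zeta_k(\xi)|$, indexed by the finitely supported sequences of integers $n_k\ge0$.
\item If $\xi$ is degenerate, then a Euclidean Laplacian splits off, and $\Lambda(\xi)=[E_0(\xi),\infty)$.
\end{itemize}

\subsection{Main theorem}

Let $P^\alpha$ be the set of $\alpha$-H\"older paths in $\Pea$, with the H\"older topology.

\begin{dfi}\label{adm}
An \emph{admissible domain} is a set $\D=\{\gamma:(\gamma,B(\gamma))\in\mathcal O\}$, where $\mathcal O$ is an open subset of $P^\alpha\times\g$, for some $\alpha$, such that
\begin{enumerate}
\item[(i)] no point $(l_\xi,\xi)$ with $\xi\in V_a$ lies on the boundary of $\mathcal O$;
\item[(ii)] $x-x^\s$ is bounded for $(\gamma,x)\in\mathcal O$.
\end{enumerate}
We put $V_\D=\{\xi\in V_a:(l_\xi,\xi)\in\mathcal O\}$ and $\Lambda_\D=\bigcup_{\xi\in V_\D}\Lambda(\xi)$.
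\end{dfi}

If $G$ is semisimple, then (ii) is automatic, and $\D=\Pea$ is admissible.

By (i), $V_\D$ is closed. By (ii) and \eqref{E0}, each set $\{\xi\in V_\D:E_0(\xi)\le R\}$ is bounded, so it meets only finitely many adjoint orbits. Hence $\Lambda_\D$ is closed.

Let $\rD_\D$ be the space of all $f\in\rD(\E_\la)$ which vanish almost surely outside $\D$. The restriction of $\fa$ to $\rD_\D$ defines a self-adjoint operator $A_\la=-\la^{-1}L_{\la,\D}$ in the $L^2$ closure of $\rD_\D$. For a Borel set $\Sigma\subset\RR$ we define the following numbers in $[0,\infty]$:
\[
N_\la(\Sigma)=\rank 1_\Sigma(A_\la),\qquad N_\infty(\Sigma)=\sum_{\xi\in V_\D}\rank1_\Sigma(M_\xi).
\]

\begin{thm}\label{main}
Let $G$ be a compact connected Lie group, let $a\in G$ be arbitrary, and let $\D$ be an admissible domain. In particular, $\D$ may be the whole of $\Pea$ if $G$ is semisimple.
\begin{enumerate}
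\item[$(1)$] Let $\Sigma'\subset\RR$ be open and let $\Sigma\subset\Sigma'$ be compact. Then
\[
\liminf_{\la\to\infty}N_\la(\Sigma')\ge N_\infty(\Sigma'),\qquad \limsup_{\la\to\infty}N_\la(\Sigma)\le N_\infty(\Sigma').
\]
\item[$(2)$] Let $R,r>0$. For all large $\la$, the set $\sigma(A_\la)\cap[0,R]$ lies in the $r$-neighborhood of $\Lambda_\D$, and $\Lambda_\D\cap[0,R]$ lies in the $r$-neighborhood of $\sigma(A_\la)$.
\item[$(3)$] Suppose that $\Lambda_\D\cap[E-r,E+r]=\{E\}$ and $m=N_\infty(\{E\})<\infty$. For all large $\la$, the spectrum of $A_\la$ in $[E-r,E+r]$ consists of exactly $m$ eigenvalues, counted with multiplicity. They converge to $E$.
\end{enumerate}
\end{thm}

\begin{rem}
The domains of \cite{a25} are sublevel sets $\{\varphi<M\}$ with no geodesic in $\{\varphi=M\}$. Here $\varphi$ is $|B|$, a H\"older norm, a Besov norm, or a maximal oscillation over short intervals, and in the last case $M$ is small. Whenever $\varphi$ is almost surely finite, it is continuous on $P^\alpha\times\g$ for a suitable $\alpha$.

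In the last three cases the domain meets only finitely many homotopy classes. Since $B-B^\s$ depends only on the homotopy class, we can arrange (ii) by intersecting $\mathcal O$ with $\{|x-x^\s|<M'\}$ for a large $M'$. Thus all these domains are admissible, and the main theorem of \cite{a25} follows from (2) and (3).

We do not need $\D$ to contain a minimal geodesic, nor its boundary to be a null set. We make no claim about the rate of convergence.
\end{rem}

Now let $G\ne\{e\}$ be simply connected, and hence semisimple. We normalize the roots $\varrho$ of a maximal torus so that $\ad\,x$ has the eigenvalues $2\pi i\varrho(x)$. For a suitable torus we can write $a=e^{\xi_0}$ with $\xi_0$ in the closed fundamental alcove. We put
\[
\theta(a)=\max_\varrho\varrho(\xi_0)\in[0,1],\qquad\text{so that}\quad 1-\theta(a)=\inf\sigma(I+T_{\xi_0}).
\]

\begin{thm}\label{gap}
Let $G\neq\{e\}$ be compact, connected and simply connected. Let $a\in G$ and $\la>0$.
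\begin{enumerate}
\item[$(1)$] The Poincar\'e inequality holds on $\Pea$. That is,
\[
\mathrm{gap}(\la,a):=\inf\Bigl\{\E_\la(f,f):\ \|f\|=1,\ \int f=0\Bigr\}>0 .
\]
\item[$(2)$] There are no constants $C_1,C_2$ such that $\Ent(f^2)\le C_1\E_\la(f,f)+C_2\|f\|^2$ for all $f\in\rD(\E_\la)$. Here $\Ent(f^2)=\int f^2\log(f^2/\|f\|^2)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
For $G$ as in Theorem~$\ref{gap}$ and every $a\in G$,
\[
\lim_{\la\to\infty}\la^{-1}\mathrm{gap}(\la,a)=1-\theta(a).
\]
On the based loop group $\Pee$, the spectrum of $-\la^{-1}L_\la$ converges to $\{0,1\}\cup[2,\infty)$ in the sense of Theorem~$\ref{main}$ $(2)$.
\end{cor}

\section{Hardy type inequalities}

The first lemma comes from completing a square in a single direction, as one does for the harmonic oscillator.

\begin{lem}\label{hardy}
Let $h\in H_0$ be piecewise smooth and let $f\in\A$. Then
\begin{gather}
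\la\int(b,h)^2f^2\le4d\,|h|^2\|f\|_*^2,\qquad \la\int|\beta|_2^2\,f^2\le d\,\|f\|_*^2,\label{h1}\\
\ep^2\|\nabla_hf\|^2\ge-\int\bigl((I+T_B)h,h\bigr)f^2-C_h\,\ep\,\|f\|_*^2 .\label{h2}
\end{gather}
\end{lem}

\begin{proof}
For $s\in\RR$, expand $\|\nabla_hf-s\la(b,h)f\|^2\ge0$ and apply \eqref{ibp} to $(b,h)f^2$. This gives
\begin{equation}\label{square}
\|\nabla_hf\|^2\ge s(1-s)\la^2\int(b,h)^2f^2-s\la\int\nabla_h(b,h)\,f^2 .
\end{equation}
By (F3) and the invariance of the inner product,
\[
\nabla_h(b,h)=|h|^2+\int_0^1\bigl\langle[\dot h,h],db\bigr\rangle .
\]

Suppose that $h$ takes values in a line $\RR u_j$. Then $[\dot h,h]=0$, and \eqref{square} with $s=1/2$ gives
\[
\la\int(b,h)^2f^2\le4|h|^2\|f\|_*^2 .
\]
The first inequality in \eqref{h1} follows by splitting a general $h$ into its $d$ components. The second follows by taking $h_r=(r\wedge t-rt)u_j$, summing over $j$, and integrating in $t$.

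For general $h$, put $c=\int_0^1[\dot h,h]\,dt$ and $\tilde h_t=\int_0^t[\dot h,h]\,dr-tc$. Then $\tilde h\in H_0$, and $\langle c,x\rangle=(T_xh,h)$ for every $x\in\g$. Hence
\[
\nabla_h(b,h)=\bigl((I+T_B)h,h\bigr)+(b,\tilde h).
\]
By \eqref{h1}, $|\int(b,\tilde h)f^2|\le C_h\ep\|f\|_*^2$. Now \eqref{square} with $s=1$ gives \eqref{h2}.
\end{proof}

By \eqref{grad} and \eqref{h1}, every $\psi\in C_c^\infty(\g)$ satisfies
\begin{equation}\label{mult}
\|f\,\nabla(\psi(B))\|\le C_\psi\|f\|_*,\qquad \|\psi(B)f\|_*\le C_\psi\|f\|_* .
\end{equation}

The next proposition is the estimate at infinity.

\begin{pro}\label{confine}
There is a constant $C$, depending only on $G$, its metric and $\la_0$, such that
\[
\int|B^\s|\,f^2\le C\|f\|_*^2\qquad(f\in\rD(\E_\la)).
\]
\end{pro}

\begin{proof}
For $x,y\in\g$, take $h_t=(\cos2\pi t-1)x+(\sin2\pi t)y$. Then $[\dot h,h]=-2\pi(1-\cos2\pi t)[x,y]$, and so $(T_Bh,h)=-2\pi\langle[x,y],B\rangle$. Thus \eqref{h2} bounds $\int\langle[x,y],B\rangle f^2$ from above by $C\|f\|_*^2$. Every $u\in\s$ is a finite sum of brackets. Therefore
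\begin{equation}\label{linear}
\int\langle u,B\rangle F^2\le C_u\|F\|_*^2\qquad(u\in\s,\ F\in\A).
\end{equation}

Let $u$ run through an orthonormal basis of $\s$ and the negatives of its vectors. Choose a smooth $\psi:\RR\to[0,1]$ which vanishes on $(-\infty,0]$ and equals $1$ on $[(2d)^{-1/2},\infty)$. Put
\[
\psi_u=\psi\Bigl(\frac{\langle u,B\rangle}{\sqrt{1+|B^\s|^2}}\Bigr).
\]
Each term $\langle u,B\rangle\psi_u^2$ is nonnegative. If $|B^\s|\ge1$, then one of them is at least $d^{-1/2}|B^\s|$. Hence
\[
\sum_u\langle u,B\rangle\psi_u^2\ge d^{-1/2}(|B^\s|-1).
\]
By \eqref{grad},
\[
|\nabla\psi_u|\le \frac{C|\nabla B|}{\sqrt{1+|B^\s|^2}}\le C(1+|\beta|_2).
\]
So \eqref{h1} gives $\|\psi_uf\|_*\le C\|f\|_*$. Apply \eqref{linear} to $F=\psi_uf$ and sum over $u$.
\end{proof}

\begin{lem}\label{lower}
Let $\xi\in\g$ and $E<E_0(\xi)$. If $\psi\in C_c^\infty(\g)$ is supported in a sufficiently small ball around $\xi$, then
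\[
\fa\bigl(\psi(B)f,\psi(B)f\bigr)\ge E\|\psi(B)f\|^2-C\ep\|f\|_*^2\qquad(f\in\rD(\E_\la)).
\]
\end{lem}

\begin{proof}
Let $h_1,\dots,h_m$ be an orthonormal eigenbasis of the negative spectral subspace of $I+T_\xi$. These paths are smooth. The continuous function $x\mapsto-\sum_i((I+T_x)h_i,h_i)$ equals $E_0(\xi)$ at $\xi$, so it exceeds $E$ near $\xi$. Sum \eqref{h2} for $\psi(B)f$ over the $h_i$, and use \eqref{mult}.
\end{proof}

Next we show that functions of bounded energy live near geodesics. Put
\[
\Xi=|\beta|_2+|e^B-a|+|\gamma-l_B|_2 .
\]

\begin{lem}\label{near}
For every $M>0$ and $f\in\rD(\E_\la)$,
\[
\la\int_{\{|B|\le M\}}\Xi^2f^2\le C_M\|f\|_*^2 .
\]
\end{lem}

\begin{proof}
Consider the matrix $K_t=\gamma_t-e-B\int_0^t\gamma_s\,ds$. We first prove that
\begin{equation}\label{K}
\Bigl|\int K_t\,g\Bigr|\le C\ep^2\int\bigl(|\nabla g|+|g|\bigr)\qquad(g\in\A,\ 0\le t\le1).
\end{equation}
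Put $\tau=t/n$, $t_i=i\tau$ and $\varphi_i(r)=\int_0^r1_{[t_i,t_{i+1}]}-r\tau$. Apply \eqref{ibp} in the direction $\varphi_iu_j$ to the entries of $u_j\gamma_{t_i}g$, and sum over $0\le i<n$ and $1\le j\le d$. We get
\[
\la\int g\sum_i(b_{t_{i+1}}-b_{t_i}-\tau B)\gamma_{t_i}
=\int\sum_{i,j}u_j\gamma_{t_i}\nabla_{\varphi_iu_j}g+\int g\sum_{i,j}\varphi_i(t_i)\,u_j^2\gamma_{t_i}.
\]
For bounded scalars $c_{ij}$, the norm of $\sum c_{ij}\varphi_iu_j$ in $H_0$ is bounded independently of $n$. Also $|\varphi_i(t_i)|\le\tau$. So the right side is at most $C\int(|\nabla g|+|g|)$ in norm. By (F1) and $d\gamma=\circ db\,\gamma$, the sum on the left converges in $L^2$ to
\[
K_t-\frac{\ep^2}2\sum_ju_j^2\int_0^t\gamma_s\,ds .
\]
This proves \eqref{K}.

Let $F=\psi(B)f$, where $\psi\in C_c^\infty(\g)$ equals $1$ on $\{|x|\le M\}$. Let $k$ be the real or imaginary part of an entry of $K_t$. Where $F\ne0$ we have $|k|+|\nabla k|\le C(1+|\beta|_2)$. Taking $g=kF^2$ in \eqref{K}, and using \eqref{h1} and \eqref{mult}, we obtain
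\[
\la\int k^2F^2\le C\|F\|_*^2+C\int|kF|\,|\nabla F|\le C\|f\|_*^2+\frac\la2\int k^2F^2 .
\]
Hence $\la\int|K_t|^2F^2\le C\|f\|_*^2$, uniformly in $t$.

The path $y=\gamma-l_B$ satisfies $y_t=K_t+B\int_0^ty_s\,ds$. Therefore
\[
y_t=K_t+B\int_0^te^{(t-s)B}K_s\,ds .
\]
For $|B|\le M$ this gives $|a-e^B|+|y|_2\le C(|K_1|+|K|_2)$. Together with \eqref{h1}, this proves the lemma.
\end{proof}

\section{Changes of variables and a log-Sobolev inequality with a potential}

\subsection{Translation by a geodesic}

Let $\xi\in V_a$. We write $\gamma=\sigma l_\xi$ with $\sigma\in\Pee$, and we put $\phi(\sigma)=\langle\xi,w_1(\sigma)\rangle$. By \eqref{right}, the formula
\begin{equation}\label{U}
(U_\xi f)(\sigma)=\Bigl(\frac{p_e}{p_a}\Bigr)^{1/2}\exp\Bigl(-\frac\la2\phi(\sigma)-\frac\la4|\xi|^2\Bigr)f(\sigma l_\xi)
\end{equation}
defines a unitary map from $L^2(\nu_{\la,a})$ onto $L^2(\nu_{\la,e})$. Since $\phi\in\A$ has all exponential moments, $U_\xi$ and its inverse preserve $\A$. Right translation commutes with $\nabla$, so
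\begin{equation}\label{Z}
U_\xi(\ep\nabla f)=(\ep\nabla+Z)U_\xi f,\qquad Z=\frac{\nabla\phi}{2\ep},\qquad
2\ep\dot Z_t=\Ad(\sigma_t)\xi-\int_0^1\Ad(\sigma_s)\xi\,ds .
\end{equation}
We shall also use
\begin{equation}\label{Zb}
|Z|\le C\ep^{-1}|\xi|\,|\sigma-e|_2,\qquad b_t(\sigma l_\xi)=b_t(\sigma)+\int_0^t\Ad(\sigma_s)\xi\,ds,
\end{equation}
where $C$ does not depend on $\xi$.

\subsection{Gross's coordinates}

Let $m_\ep$ be the centered Gaussian measure on $\g$ with covariance $\ep^2I$. On $\Pea\times\g$ we use the measure $\pi_\la=\nu_{\la,a}\otimes m_\ep$ and the $H$-valued gradient $\tn=(\nabla,\partial_v)$.

Fix a small $r_0>0$. The map $(\gamma,v)\mapsto l_v\gamma$ is a bijection from $\{|v|<r_0\}$ onto the set of paths in $P_e(G)$ which end in $\{e^va:|v|<r_0\}$. Composing it with the map in (F4), we obtain an almost surely injective map into $W$:
\begin{equation}\label{Psi}
\Psi(\gamma,v)=\ep^{-1}w(l_v\gamma)=\ep^{-1}\Bigl(w(\gamma)+\int_0^\cdot\Ad(\gamma_s^{-1})v\,ds\Bigr).
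\end{equation}
Let $j$ be the Jacobian of $\exp$. By \eqref{left}, the Wiener measure on the image of $\Psi$ corresponds to $q\,\pi_\la$, where
\[
q=c_{\la,a}\,j(v)\,e^{-\la\langle v,B\rangle},\qquad c_{\la,a}=(2\pi\ep^2)^{d/2}p_a .
\]
The short time behavior of the heat kernel gives $c_{\la,a}\le c_{\la,e}\le C$, and $c_{\la,e}\to1$ as $\la\to\infty$. The operator
\[
QF=1_{\{|v|<r_0\}}\,q^{1/2}\,F\circ\Psi
\]
is a partial isometry from $L^2(W)$ to $L^2(\pi_\la)$, and $QQ^*=1_{\{|v|<r_0\}}$.

Consider functions supported in $\{|v|\le r\}$, with $r<r_0$. Among these, the bijection above matches cylindrical functions with cylindrical functions. Since $q^{\pm1}$ belongs to every $L^p$ on $\{|v|<r_0\}$, both $Q$ and $Q^*$ preserve $\A$ among such functions.

In the right trivialization, the derivative of $(\gamma,v)\mapsto l_v\gamma$ is the following operator on $H=H_0\oplus\g$:
\[
\mathsf P(v)(h,x)_t=\Ad(e^{tv})h_t+\int_0^t\Ad(e^{sv})x\,ds .
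\]
It satisfies $\|\mathsf P(v)-I\|\le C|v|$. Put $\mathsf R=\mathsf P(v)^*O_{l_v\gamma}$. By (F4), and for small $r_0$,
\begin{equation}\label{R}
\ep\tn(F\circ\Psi)=\mathsf R\,(DF)\circ\Psi,\qquad \|\mathsf R^{-1}\|\le2,\qquad \|\mathsf R-I\|\le C\bigl(|v|+|\gamma-e|_\infty\bigr).
\end{equation}
Finally, \eqref{grad} gives
\begin{equation}\label{logq}
|\tn\log q|\le C\bigl(1+\la|B|+\la|v|\,|b|_2\bigr).
\end{equation}

The entropy bound below is the inequality of Gross \cite{g91}, with the dependence on $\la$ found in \cite{a08} but without the sharp constants. We include Gross's argument because we also need the second term on the left.

\begin{lem}\label{lsi}
For $f\in\A$,
\[
\Ent(f^2)+\la\int[\gamma]_\alpha^2\,f^2\le C\,\mathcal N(f),\qquad
\mathcal N(f):=\fa(f,f)+\int\bigl(1+\la|B|^2+|b|_2^2\bigr)f^2 .
\]
\end{lem}

\begin{proof}
Let $\|f\|=1$. Fix an even function $u\in C_c^\infty(\{|v|<r_0\la_0^{1/2}\})$ with $\int u^2dm_1=1$. Put $\tilde f=f(\gamma)u(v/\ep)$ and $F=Q^*\tilde f$. Then $\|F\|=1$ and $F\circ\Psi=q^{-1/2}\tilde f$. Since $|v|\le C\ep$ on the support of $\tilde f$, \eqref{R} and \eqref{logq} give
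\[
\|DF\|^2\le4\ep^2\int\Bigl|\tn\tilde f-\frac12\tilde f\,\tn\log q\Bigr|^2d\pi_\la\le C\mathcal N(f).
\]
The Gaussian logarithmic Sobolev inequality \cite{g75} now gives $\Ent(F^2)\le2\|DF\|^2\le C\mathcal N(f)$. On the other hand,
\[
\Ent(F^2)=\Ent(f^2)+\int u^2\log u^2\,dm_1-\int\tilde f^2\log q\,d\pi_\la\ge\Ent(f^2)-C .
\]
Here the term $\la\langle v,B\rangle$ in $\log q$ integrates to zero because $u$ is even. This proves the entropy bound.

Let $\gamma'$ be the path in $P_e(G)$ which corresponds to $\omega$. It solves an It\^o equation with diffusion coefficient $O(\ep)$ and drift $O(\ep^2)$. The Burkholder and Garsia--Rodemich--Rumsey inequalities therefore give $E\exp(c\la[\gamma']_\alpha^2)\le2$, for some $c>0$ independent of $\la$. By the entropy inequality,
\[
c\la\, E\bigl([\gamma']_\alpha^2F^2\bigr)\le\Ent(F^2)+\log2 .
\]
For $\gamma'=l_v\gamma$ we have $[\gamma]_\alpha\le[\gamma']_\alpha+C|v|$. The second bound follows.
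\end{proof}

\subsection{Localization of functions of bounded energy}

\begin{pro}\label{local}
Let $\D$ be admissible and let $M>0$. Let $\mathcal U\subset\g$ be an open set containing $\{\xi\in V_\D:|\xi|\le M\}$. Uniformly in $f\in\rD_\D$ with $\|f\|_*\le1$,
\[
\int_{\{|B|>M\}}f^2\le\frac CM,\qquad \lim_{\la\to\infty}\int_{\{|B|\le M,\ B\notin\mathcal U\}}f^2=0,
\]
where $C$ does not depend on $M$.
\end{pro}

\begin{proof}
The first bound follows from Proposition~\ref{confine} and Definition~\ref{adm} (ii).

For the second, fix $\alpha'\in(\alpha,1/2)$, and let $\psi\in C_c^\infty(\g)$ equal $1$ on $\{|x|\le M\}$. By \eqref{h1} and \eqref{mult}, $\mathcal N(\psi(B)f)\le C_M\la\|f\|_*^2$. So Lemma~\ref{lsi} gives
\[
\int_{\{|B|\le M\}}[\gamma]_{\alpha'}^2f^2\le C_M .
\]
For $L,\delta>0$, consider the compact subset
\[
\bigl\{(\gamma,x):\ [\gamma]_{\alpha'}\le L,\ |x|\le M,\ |e^x-a|+|\gamma-l_x|_2\le\delta\bigr\}
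\]
of $P^\alpha\times\g$. As $\delta\downarrow0$, these sets decrease to a set of points $(l_\xi,\xi)$ with $\xi\in V_a$ and $|\xi|\le M$. By Definition~\ref{adm} (i), none of these points belongs to the closed set $\{(\gamma,x)\in\overline{\mathcal O}:x\notin\mathcal U\}$. Hence the compact set misses this closed set for some $\delta=\delta(L)>0$.

By Lemma~\ref{near} and Chebyshev's inequality, the second integral is therefore at most $C_M(L^{-2}+\ep^2\delta^{-2})$. Let $\la\to\infty$, and then $L\to\infty$.
\end{proof}

\section{Cut-off functions and comparison with the Ornstein--Uhlenbeck type operators}

We begin with a standard comparison principle (compare \cite{post}). For any nonnegative closed form $\mathfrak b$, we write $\|f\|_*^2=\mathfrak b(f,f)+\|f\|^2$.

\begin{lem}\label{abstract}
For each $\la$, let $\mathfrak b,\mathfrak b'$ be nonnegative closed forms on two Hilbert spaces, with operators $A,A'$. Let $J$ be a contraction from the first space to the second, such that $J$ and $J^*$ preserve the form domains. Suppose that
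\[
|\mathfrak b'(Jf,F)-\mathfrak b(f,J^*F)|\le\delta_\la\|f\|_*\|F\|_*,\qquad \lim_{\la\to\infty}\delta_\la=0 .
\]
Then $\|J\varphi(A)-\varphi(A')J\|\to0$ for every $\varphi\in C_c(\RR)$.
\end{lem}

\begin{proof}
Take $f=(A+1)^{-1}x$ and $F=(A'+1)^{-1}y$. Then
\[
\mathfrak b'(Jf,F)-\mathfrak b(f,J^*F)=\bigl(J(A+1)^{-1}x-(A'+1)^{-1}Jx,\ y\bigr).
\]
Also $\|f\|_*\le\|x\|$ and $\|F\|_*\le\|y\|$. Hence $\|J(A+1)^{-1}-(A'+1)^{-1}J\|\le\delta_\la$. Convergence for polynomials in the resolvents follows, and the Weierstrass theorem completes the proof.
\end{proof}

Gross's coordinates add a variable $v$. We give it a large weight, so that it does not affect the lowlying spectrum. Fix $\kappa\ge1$, and let $S$ be the operator on $H=H_0\oplus\g$ which is $1$ on $H_0$ and $\sqrt\kappa$ on $\g$. For $\xi\in V_\D$, put
\[
\partial=\ep S\tn\quad\text{on }\Pea\times\g,\qquad \partial'=SD+\tfrac12T_\xi\eta\quad\text{on }W .
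\]
The form $\|\partial f\|^2$, with the Dirichlet condition on $\D\times\g$, and the form $\|\partial'F\|^2$ have the operators
\[
\tilde A_\la=A_\la\otimes1+\kappa\,(1\otimes\mathsf N),\qquad \tilde M_\xi=M_\xi\otimes1+\kappa\,(1\otimes\mathsf N).
\]
Here $\mathsf N$ is the number operator in the variable $v$, respectively $\omega_1$. Let $\Pi_0$ be the projection onto the constants in this variable. For $\varphi\in C_c((-\infty,\kappa))$ we have
\begin{equation}\label{tensor}
\varphi(\tilde A_\la)=\varphi(A_\la)\otimes\Pi_0,\qquad \varphi(\tilde M_\xi)=\varphi(M_\xi)\otimes\Pi_0 .
\end{equation}

In the rest of this section, $\pi_\la,\Psi,q,Q$ are the objects of Section 4.2 for the end point $e$. With $b,B,w$ evaluated at $\sigma\in\Pee$, define
\[
\rho_1=|v|+[\sigma]_\alpha+|b|_2,\qquad \rho_2=|B|+|w_1|+|\sigma-e-w|_2 .
\]
Let $\chi_0:\RR\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For large $\la$, put
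\[
\chi=\chi_0(\ep^{-3/4}\rho_1)\,\chi_0(\ep^{-3/2}\rho_2),\qquad J_\xi=Q^*\chi\,U_\xi ,
\]
where $U_\xi$ acts in the path variable only.

\begin{lem}\label{cutoff}
We have $\ep|\tn\chi|\le C\ep^{1/4}$. As $\la\to\infty$, the $\pi_\la$-measure of $\{\chi=1\}$ and the Wiener measure of $\Psi(\{\chi=1\})$ both tend to $1$.
\end{lem}

\begin{proof}
By \eqref{grad}, $|\tn\rho_1|\le C(1+\rho_1)$. For $h\in H_0$, (F3) gives
\[
\nabla_hw_1=\int_0^1(\Ad(\sigma_s^{-1})-I)\dot h_s\,ds,\qquad
\nabla_h(\sigma_t-w_t)=h_t(\sigma_t-e)-\int_0^t(\Ad(\sigma_s^{-1})-I)\dot h_s\,ds .
\]
Together with \eqref{grad}, this shows that $|\tn\rho_2|\le C\rho_1$. The gradient bound follows.

Now work on $W$. Let $\gamma'$ be the path which corresponds to $\omega$, and let $b'=b(\gamma')$. Write $X=O_P(\ep^k)$ if the laws of $\ep^{-k}X$ are tight. The equations $d\gamma'=\ep\gamma'\circ d\omega$ and $db'=\ep\Ad(\gamma')\circ d\omega$ give
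\[
[\gamma']_\alpha=O_P(\ep),\qquad |\gamma'-e-\ep\omega|_\infty+|b'-\ep\omega|_\infty=O_P(\ep^2).
\]
With probability tending to $1$, we can therefore write $\gamma'=l_v\sigma$, where $v=\ep\omega_1+O_P(\ep^2)$.

We have $\sigma=l_{-v}\gamma'$ and $b_t(\sigma)=-tv+\int_0^t\Ad(e^{-sv})\,db'_s$, where the integral is defined by integration by parts. These identities and \eqref{Psi} show that each of $\sigma-e$, $b(\sigma)$ and $w(\sigma)$ equals $\ep\eta+O_P(\ep^2)$, uniformly in time. Since $\eta_1=0$, we get $\rho_1=O_P(\ep)$ and $\rho_2=O_P(\ep^2)$. This proves the assertion about the Wiener measure.

On $\{\chi=1\}$ we have $\la|\langle v,B\rangle|\le\ep^{1/4}$, so $q\to1$ uniformly there. The assertion about $\pi_\la$ follows.
\end{proof}

\begin{pro}\label{J}
Let $\xi\in V_\D$, degenerate or not.
\begin{enumerate}
\item[$(1)$] For every $\varphi\in C_c(\RR)$, we have $\|J_\xi\varphi(\tilde A_\la)-\varphi(\tilde M_\xi)J_\xi\|\to0$.
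\item[$(2)$] For every $F\in L^2(W)$, we have $\|J_\xi^*F\|\to\|F\|$. If $\xi'\neq\xi$, then $J_\xi^*$ and $J_{\xi'}^*$ have orthogonal ranges for large $\la$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $\mathcal K=\{\rho_1\le2\ep^{3/4},\ \rho_2\le2\ep^{3/2}\}$. On $\mathcal K$, by \eqref{Zb}, the path $\gamma=\sigma l_\xi$ satisfies
\[
[\gamma-l_\xi]_\alpha+|B(\gamma)-\xi|\le C\ep^{3/4}.
\]
For large $\la$, the function $J_\xi^*F$ is therefore supported in $\D\times\g$, and the supports for different $\xi$ are disjoint. Together with Lemma~\ref{cutoff}, this proves (2).

For (1), note that $U_\xi\partial U_\xi^{-1}=\partial_\xi:=\ep S\tn+Z$ by \eqref{Z}. We compare $\partial_\xi$ with $\partial'$ on $\mathcal K$, and regard $\eta$ as a function of $(\sigma,v)$ through $\Psi$.

By \eqref{Psi}, $|\ep\eta-w|_2\le|w_1|+C\rho_1^2$. Hence $|\sigma-e-\ep\eta|_2\le C\ep^{3/2}$. Moreover
\[
\Ad(\sigma_t)\xi-\xi=[\sigma_t-e,\xi]\,\sigma_t^{-1}=[\sigma_t-e,\xi]+O(\rho_1^2).
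\]
Using \eqref{Z}, \eqref{R} and \eqref{logq}, we conclude that on $\mathcal K$
\[
\bigl|Z-\tfrac12T_\xi\eta\bigr|\le C\ep^{1/2},\quad |T_\xi\eta|\le C\ep^{-1/4},\quad
\|\mathsf R-I\|\le C\ep^{3/4},\quad \ep|\tn\log q|\le C\ep^{1/2}.
\]

Let $F\in\A$ and $g=QF$. Then
\[
\partial_\xi g=q^{1/2}\Bigl(S\mathsf R\,(DF)\circ\Psi+\bigl(Z+\tfrac\ep2S\tn\log q\bigr)F\circ\Psi\Bigr).
\]
On $\Psi(\mathcal K)$ we have $|DF|\le|\partial'F|+C\ep^{-1/4}|F|$. Therefore
\begin{equation}\label{pointwise}
|\partial_\xi g-Q\partial'F|\le C\ep^{1/2}\bigl(|Q\partial'F|+|g|\bigr)\qquad\text{on }\mathcal K .
\end{equation}
For small $\ep$, we may replace $|Q\partial'F|$ on the right by $|\partial_\xi g|$.

Apply \eqref{pointwise} first to $F$, and then to $J_\xi f$ in place of $F$, where $f\in\A$. Using the gradient bound in Lemma~\ref{cutoff}, we obtain
\[
\|\partial J_\xi^*F-J_\xi^*\partial'F\|\le C\ep^{1/4}\|F\|_*,\qquad
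\|\partial'J_\xi f-J_\xi\partial f\|\le C\ep^{1/4}\|f\|_* .
\]
Here $J_\xi$ and $J_\xi^*$ act componentwise on $H$-valued functions. Since the gradients are closed, these bounds extend to the form domains. By the first paragraph, $J^*_\xi F$ satisfies the Dirichlet condition. Finally $(J_\xi\partial f,\partial'F)=(\partial f,J_\xi^*\partial'F)$, so Lemma~\ref{abstract} applies with $\delta_\la=C\ep^{1/4}$.
\end{proof}

At a nondegenerate geodesic, $J_\xi$ retains all the nearby mass of a function of bounded energy.

\begin{lem}\label{capture}
Let $\xi\in V_\D$ be nondegenerate. There is a function $\psi\in C_c^\infty(\g)$, equal to $1$ near $\xi$, such that
\[
\|J_\xi(f\otimes1)\|^2\ge\|\psi(B)f\|^2-o(1)
\]
as $\la\to\infty$, uniformly in $f\in\rD(\E_\la)$ with $\|f\|_*\le1$.
\end{lem}

\begin{proof}
Choose $0\le\psi\le1$, supported in a ball on which $|x-\xi|\le C|e^x-a|$. It suffices to consider $f\in\A$. Put $g=U_\xi(\psi(B)f)$.

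Where $g(\sigma)\neq0$, the path $\gamma=\sigma l_\xi$ satisfies $|B(\gamma)-\xi|+|\gamma-l_\xi|_2\le C\,\Xi(\gamma)$. By \eqref{Zb},
\[
|B(\sigma)|+|b(\sigma)|_2+\ep|Z|\le C\,\Xi(\gamma).
\]
Now \eqref{Z}, \eqref{mult} and Lemma~\ref{near} show that $\mathcal N(g)\le C$ on $\Pee$. By Lemma~\ref{lsi}, $\int g^2\log^+(g^2)\,d\nu_{\la,e}\le C$. For every $L>1$ it follows that
\[
\int_{\{\chi\ne1\}}g^2\,d\pi_\la\le L\,\pi_\la(\chi\neq1)+\frac C{\log L}.
\]
By Lemma~\ref{cutoff}, the left side is uniformly $o(1)$. Finally,
\[
\|J_\xi(f\otimes1)\|=\|\chi U_\xi f\|\ge\|\chi g\|,\qquad \|g\|=\|\psi(B)f\| . \qedhere
\]
\end{proof}

\section{Proof of the main theorem}

The next lemma shows that geodesics with large $E_0$ carry no lowlying spectrum. We shall use it for the degenerate ones.

\begin{lem}\label{exclude}
Let $\Sigma\subset[0,\infty)$ be compact and nonempty, and let $E_0(\xi)>\max\Sigma$. There is a function $\psi\in C_c^\infty(\g)$, equal to $1$ near $\xi$, such that $\|\psi(B)1_\Sigma(A_\la)\|\to0$.
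\end{lem}

\begin{proof}
Fix $E$ with $\max\Sigma<E<E_0(\xi)$, and take $\psi$ as in Lemma~\ref{lower} with $0\le\psi\le1$. We write $\psi$ for $\psi(B)$. By \eqref{mult},
\[
|\fa(\psi f,g)-\fa(f,\psi g)|\le C\ep\|f\|_*\|g\|_* .
\]
So Lemma~\ref{abstract} applies with $J=\psi$ and $A=A'=A_\la$.

Choose $\varphi\in C_c(\RR)$ with $\varphi(x)=x$ on $\Sigma$ and $\varphi\le\max\Sigma$ everywhere. Uniformly in unit vectors $f\in\Ran1_\Sigma(A_\la)$,
\begin{align*}
\fa(\psi f,\psi f)&=\fa(f,\psi^2f)+o(1)=(\psi\varphi(A_\la)f,\psi f)+o(1)\\
&=(\varphi(A_\la)\psi f,\psi f)+o(1)\le(\max\Sigma)\|\psi f\|^2+o(1).
\end{align*}
Comparison with Lemma~\ref{lower} gives $(E-\max\Sigma)\|\psi f\|^2\le o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main}$]
We first prove the lower bound in (1). Let $k\le N_\infty(\Sigma')$ be finite. There are distinct $\xi_1,\dots,\xi_N\in V_\D$, a compact set $\Sigma_0\subset\Sigma'$, and a $k$-dimensional subspace $\mathcal F$ of $\bigoplus_i\Ran1_{\Sigma_0}(M_{\xi_i})$. Choose $\varphi\in C_c(\Sigma')$ equal to $1$ on $\Sigma_0$, and choose $\kappa$ to the right of its support.

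For $F=(F_i)\in\mathcal F$, put $f=\sum_iJ_{\xi_i}^*(F_i\otimes1)$. By Proposition~\ref{J} and \eqref{tensor},
\[
\|f\|\to\|F\|,\qquad \|\varphi(\tilde A_\la)f-f\|\to0,
\]
uniformly on the unit sphere of $\mathcal F$. So the map $F\mapsto\varphi(\tilde A_\la)f$ is injective for large $\la$. By \eqref{tensor}, $k\le\rank\varphi(A_\la)\le N_\la(\Sigma')$.

Next we prove the upper bound in (1). We may assume that $N_\infty(\Sigma')<\infty$ and that $\Sigma$ is a nonempty subset of $[0,\infty)$. Then the open set $\Sigma'$ misses $[E_0(\xi),\infty)$ for every degenerate $\xi\in V_\D$. So $E_0(\xi)>\max\Sigma$ for all such $\xi$.

Below, $f$ is a unit vector in $\Ran1_\Sigma(A_\la)$, and all estimates are uniform in $f$. Note that $\|f\|_*^2\le1+\max\Sigma$. By Proposition~\ref{local}, we can fix $M$ such that $\int_{\{|B|>M\}}f^2\le1/2$.

To each point $\xi$ of the compact set $\{\xi\in V_\D:|\xi|\le M\}$ we attach a function $\psi_\xi$. We take it from Lemma~\ref{capture} if $\xi$ is nondegenerate, and from Lemma~\ref{exclude} otherwise. Finitely many of the interiors of the sets $\{\psi_\xi=1\}$ cover this compact set. Let $\mathcal U$ be their union, and let $\xi_1,\dots,\xi_N$ be the nondegenerate points among the finitely many chosen. Proposition~\ref{local} and Lemmas~\ref{exclude} and \ref{capture} give
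\[
\sum_{i=1}^N\|J_{\xi_i}(f\otimes1)\|^2\ge\sum_{i=1}^N\|\psi_{\xi_i}(B)f\|^2-o(1)\ge\frac12-o(1).
\]

Here we take $\varphi\in C_c(\Sigma')$ equal to $1$ on $\Sigma$, and $\kappa$ to the right of its support. By Proposition~\ref{J} (1),
\[
\varphi(\tilde M_{\xi_i})J_{\xi_i}(f\otimes1)=J_{\xi_i}(f\otimes1)+o(1).
\]
Therefore the linear map $f\mapsto\bigl(\varphi(\tilde M_{\xi_i})J_{\xi_i}(f\otimes1)\bigr)_{i\le N}$ is injective on $\Ran1_\Sigma(A_\la)$ for large $\la$. By \eqref{tensor}, its range has dimension at most $N_\infty(\Sigma')$. This proves (1).

For the first inclusion in (2), apply the upper bound with
\[
\Sigma=\{x\in[0,R]:\mathrm{dist}(x,\Lambda_\D)\ge r\},\qquad \Sigma'=\RR\setminus\Lambda_\D .
\]
For the second, cover $\Lambda_\D\cap[0,R]$ by finitely many open intervals of length $r$ centered at its points, and apply the lower bound to each of them.

For (3), the upper bound gives $N_\la([E-r,E+r])\le m$ for large $\la$. For each $r'\in(0,r)$, the lower bound gives $N_\la((E-r',E+r'))\ge m$ for large $\la$.
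\end{proof}

\section{The spectral gap and the log-Sobolev inequality}

In this section $G\neq\{e\}$ is simply connected, so $B^\s=B$. We use two published results.

\begin{enumerate}
\item[(G)] (Gross \cite{g93}) For every bi-invariant metric, a function in the domain of the Dirichlet form on $\Pee$ whose gradient vanishes is almost surely constant. Rescaling the metric shows that this holds for every $\la$.
\item[(W)] (Wang \cite[Corollary 1.2]{wang}) Let $\E$ be a symmetric, conservative, irreducible Dirichlet form on a probability space. Suppose that $\|f\|^2\le C_1\E(f,f)+C_2\|f\|_{L^1}^2$ for some constants $C_1,C_2$ and all $f\in\rD(\E)$. Then $\E$ satisfies a Poincar\'e inequality.
\end{enumerate}

\begin{proof}[Proof of Theorem~$\ref{gap}$]
Here $\la$ is fixed, and constants may depend on it.

(1) Let $\|f\|_*=1$. Proposition~\ref{confine} gives $\int_{\{|B|>M\}}f^2\le C/M$. Let $\psi\in C_c^\infty(\g)$ equal $1$ on $\{|x|\le M\}$, and apply Lemma~\ref{lsi} to $\psi(B)f$. By \eqref{h1} and \eqref{mult}, we get
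\[
\int_{\{|B|\le M\}}f^2\log^+(f^2)\le C_M .
\]
For $L>1$ it follows that
\[
\int_{\{|f|>L\}}f^2\le\frac CM+\frac{C_M}{\log L}.
\]
Choose $M$, and then $L$, so that the right side is at most $1/2$. By homogeneity, every $f\in\rD(\E_\la)$ satisfies
\[
\|f\|^2\le\tfrac12\|f\|_*^2+L\|f\|_*\|f\|_{L^1}\le\tfrac34\|f\|_*^2+L^2\|f\|_{L^1}^2 .
\]
That is, $\|f\|^2\le3\fa(f,f)+4L^2\|f\|_{L^1}^2$.

By (W), it remains to check irreducibility. Let $\nabla f=0$. After truncation we may assume that $f$ is bounded. Take $\xi\in V_a$, and put $g(\sigma)=f(\sigma l_\xi)$. The density in \eqref{right} is bounded above and away from zero on $\{|\phi|\le2n\}$. Hence $g\,\chi_0(\phi/n)$ belongs to the domain of the form on $\Pee$, and its gradient is $n^{-1}g\,\chi_0'(\phi/n)\nabla\phi$. Since $\nabla\phi$ is bounded, letting $n\to\infty$ shows that $g$ is in that domain and that $\nabla g=0$. By (G), $g$ is constant, and so is $f$.

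(2) Suppose that the inequality holds. For $\delta>0$, let $g$ be the function $\chi_0(|\sigma-e|_\infty/\delta)$, normalized in $L^2(\nu_{\la,e})$. It is not zero, because the bridge stays in any neighborhood of $e$ with positive probability.

For $\xi\in V_a$, put $f_\xi=U_\xi^{-1}g$, so that $\|f_\xi\|=1$. By \eqref{U},
\[
\Ent(f_\xi^2)=\frac\la2|\xi|^2+\la\int\langle\xi,w_1\rangle g^2\,d\nu_{\la,e}+\Ent(g^2)+\log\frac{p_a}{p_e}.
\]
By \eqref{Z} and \eqref{Zb},
\[
\E_\la(f_\xi,f_\xi)\le2\int|\nabla g|^2d\nu_{\la,e}+C\la^2\delta^2|\xi|^2,
\]
where $C$ depends on neither $\delta$ nor $\xi$.

The set $V_a$ contains a translate of the integral lattice of a maximal torus, so it is unbounded. Divide the assumed inequality by $|\xi|^2$, and let $|\xi|\to\infty$ with $\delta$ fixed. We obtain $\la/2\le C_1C\la^2\delta^2$. This is false for small $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor}$]
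We apply Theorem~\ref{main} with $\D=\Pea$, and write $\theta=\theta(a)$. By \eqref{E0}, $E_0(\xi_0)=0$. If $\theta=1$, then $\xi_0$ is degenerate. So $\Lambda_\D=[0,\infty)$, and the limit of $\la^{-1}\mathrm{gap}(\la,a)$ is $0$.

Let $\theta<1$. Then $0$ is a simple eigenvalue of $M_{\xi_0}$, and the next point of $\Lambda(\xi_0)$ is $1-\theta$.

Let $\mathfrak t$ be the Lie algebra of the chosen torus, and let $\Gamma=\{k\in\mathfrak t:e^k=e\}$. Since $G$ is simply connected, the closed alcove is a fundamental domain for the group generated by $\Gamma$ and the Weyl group (see \cite[Chapter V]{btd}). So the only $k\in\Gamma$ with $|\varrho(k)|\le1$ for all roots is $k=0$. The roots are integers on $\Gamma$. Hence every nonzero $k\in\Gamma$ has a root with $\varrho(k)\ge2$.

Every $\xi\in V_a$ lies in the Lie algebra of the centralizer of $a$. It is therefore conjugate, under the identity component of this centralizer, to some $\xi_0+k$ with $k\in\Gamma$. Because $\theta<1$, this Lie algebra is $\ker\ad\,\xi_0$, so the identity component fixes $\xi_0$. Thus $\xi\ne\xi_0$ forces $k\neq0$, and \eqref{E0} gives
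\[
E_0(\xi)\ge2\bigl(2-\theta-1\bigr)=2(1-\theta).
\]
Consequently $N_\infty((-\infty,1-\theta))=1$ and $1-\theta\in\Lambda_\D$. Since the constants lie in the kernel of $A_\la$, Theorem~\ref{main} gives the stated limit.

For $a=e$ we have $\xi_0=0$ and $\Lambda(0)=\{0,1,2,\dots\}$, and every other $\xi\in V_e$ has $E_0(\xi)\ge2$. Let $k$ be the coroot of a long root $\varrho$ of a simple factor. Then $\varrho(k)=2$, and all roots other than $\pm\varrho$ take values in $\{0,\pm1\}$ at $k$. So $k$ is degenerate and $E_0(k)=2$. Hence $\Lambda_\D=\{0,1\}\cup[2,\infty)$.
\end{proof}

\end{document}
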